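# Localization for higher Chow groups of Noetherian schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the localization theorem for Bloch's cycle complexes, simplicial and cubical, on every Noetherian universally catenary scheme with a dimension function. The theorem is integral and needs no base scheme and no sheafification. It follows that Bloch's complexes satisfy Nisnevich descent, in particular on arithmetic schemes, and that they form the first page of a spectral sequence converging to $G$-theory. For finite-dimensional separated regular schemes we deduce the Riemann–Roch and Beilinson–Lichtenbaum isomorphisms. The proof uses Gröbner degenerations and an acyclic complex of monomial maps in place of blow-ups of faces.

## 1. Introduction

Throughout, $X$ is a Noetherian universally catenary scheme with a dimension function $\delta$. This is the standard setting for ordinary Chow groups [St, Tag 02QL]. It includes every scheme of finite type over a regular Noetherian scheme.

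A scheme of finite type over $X$ carries the dimension function $\delta(y)=\delta(x)+\operatorname{trdeg}(\kappa(y)/\kappa(x))$, where $x$ is the image of $y$. For a locally closed subset $W$ we put $\dim W=\max_{w\in W}\delta(w)$.

Let $\Delta^n=\operatorname{Spec}\mathbb Z[t_0,\dots,t_n]/(\sum t_i-1)$. The group $z_d(X,n)$ is free on the integral closed $W\subset X\times\Delta^n$ of dimension $d+n$ that meet $X\times F$ in dimension at most $d+m$ for every face $F\cong\Delta^m$. The homology of $z_d(X,\bullet)$ is $\mathrm{CH}_d(X,n)$. The cubical complex $z_d^\square(X,\bullet)$ is defined in the same way from $\square^n=\mathbb A^n$, with faces given by $y_i\in\{0,1\}$, modulo degenerate cycles.

### Previous results

- Bloch [Bl86, Bl94] proved localization for quasi-projective schemes over a field. He used Spivakovsky's solution of Hironaka's polyhedra game.
- Levine [Le01] extended it to schemes of finite type over a regular base $S$ of dimension at most one. He obtains localization for the complexes themselves when $S$ is semi-local, and otherwise after sheafifying over $S$. He also constructs the spectral sequence to $G$-theory in that setting. Higher Chow groups of arithmetic schemes have therefore been defined as hypercohomology groups [Le01, Ge, Sp, Ta].
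- Park [Pa] gave a cubical argument over a field, using the Bloch–Levine blow-up theorem. Xu [Xu] compared the cubical and simplicial complexes for smooth schemes over discrete valuation rings and certain semi-local principal ideal domains, and after sheafification over Dedekind rings.
- Motivic cohomology theories for all quasi-compact quasi-separated schemes now exist [BEM, Bo], but they are not defined by cycles.

### New results

**Theorem A.** Let $Z\subset X$ be closed, with complement $U$. For every $d$, restriction is a quasi-isomorphism
$$z_d(X,\bullet)/z_d(Z,\bullet)\longrightarrow z_d(U,\bullet).$$
The complexes $z_d^\square$ and $z_d$ are naturally quasi-isomorphic, and the same statement holds for $z_d^\square$.

To my knowledge this is new already for $X=\operatorname{Spec}\mathbb Z$, and even a sheafified version was not known over general bases of dimension at least two.

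**Corollary B.** If $X$ has finite Krull dimension, then
$$\mathrm{CH}_d(X,n)=\mathbb H^{-n}(X_{\rm Zar},z_d)=\mathbb H^{-n}(X_{\rm Nis},z_d).$$
In particular, the motivic cohomology of a smooth scheme of finite type over a Dedekind domain is computed by Bloch's complex of global cycles.

**Theorem C.** If $X$ has finite Krull dimension, there is a strongly convergent spectral sequence
$$E^1_{d,n-d}=\mathrm{CH}_d(X,n)\ \Longrightarrow\ G_n(X).$$

For regular $X$, take $\delta(x)=-\dim\mathcal O_{X,x}$. Put $z^q=z_{-q}$, $\mathrm{CH}^q=\mathrm{CH}_{-q}$ and $H^i(X,\mathbb Z/m(q))=H_{2q-i}(z^q(X,\bullet)/m)$.

**Theorem D.** Let $X$ be any separated regular Noetherian scheme of finite Krull dimension, and let $q\ge0$.

1. $\mathrm{CH}^q(X,n)_{\mathbb Q}\cong K_n(X)^{(q)}_{\mathbb Q}$, the Adams eigenspace of weight $q$.
2. If $m$ is invertible on $X$, the cycle map $H^i(X,\mathbb Z/m(q))\to H^i_{\text{ét}}(X,\mu_m^{\otimes q})$ is bijective for $i\le q$ and injective for $i=q+1$.
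3. If a prime $p$ is a nonzerodivisor on $X$, then $H^i(X,\mathbb Z/p^r(q))\to H^i_{\text{ét}}(X[1/p],\mu_{p^r}^{\otimes q})$ is bijective for $i\le q-1$ and injective for $i=q$.

The proof of Theorem A uses no earlier localization theorem or moving lemma for higher Chow groups. Theorems C and D are reduced by localization to known results over fields. We do not construct products, or an integral comparison with [BEM, Bo], for general regular schemes.

### Method

We must move a cycle on $U\times\Delta^n$ so that its closure over $X$ meets all faces properly. There are three steps.

1. Subdivide barycentrically, taking the barycentres to be coordinates on an affine space $B$. Each piece of the cycle is then controlled by a torus action on $B$.
2. Subdivide again by monomial maps whose exponents lie in a common Gröbner cone. Closures then have the correct fibre dimensions. Such maps form an acyclic complex, so the subdivision and its homotopy exist for formal reasons.
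3. Return from $X\times B$ to $X$ by transfers of coprime degrees.

The moving works over all of $B$, so we never have to choose a general point or a unit. This is what removes the hypotheses on the base.

Generic subdivision, monomial charts and coprime transfers go back to [Bl94, Le01]. Equidimensional supports come from [Su, FV]. The use of Gröbner degenerations is suggested by tropical compactification [Te].

## 2. Supports

Products are over $\mathbb Z$. An *affine space* is a scheme $P\cong\mathbb A^{|P|}_{\mathbb Z}$. Colimits of spectra are homotopy colimits, and complexes are regarded as Eilenberg–Mac Lane spectra.

We use two properties of dimension. Passing to the closure does not change it. A closed subset of a nonempty $W$ containing no generic point of $W$ has smaller dimension than $W$.

### 2.1. Dimension conditions

Fix $d$ and put $\gamma(x)=\delta(x)-d$. Let $B$ and $P$ be affine spaces. The following definitions apply equally over $U$.

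- A locally closed $W\subset X\times P$ is **small** if $\dim W\le d+|P|$. Equivalently, every fibre $W_x$ has codimension at least $\gamma(x)$ in $P_{\kappa(x)}$.
- A closed $W\subset X\times B\times\Delta^n$ is **admissible** if $W\cap(X\times B\times F)$ is small in $X\times B\times F$ for every face $F$, including $\Delta^n$.
- A closed $W\subset X\times B\times P$ is **uniform** if, for every field $k$ and every $(x,s)\in(X\times P)(k)$, the fibre $W_{x,s}$ has codimension at least $\gamma(x)$ in $B_k$.

Uniform sets are small, and they remain uniform after pullback along any morphism $P'\to P$. In particular, uniform subsets of $X\times B\times\Delta^n$ are admissible.

### 2.2. Two functors

Consider the category of pairs $(P,W)$ with $W\subset U\times P$ closed and small. A morphism $(P',W')\to(P,W)$ is a map $f:P'\to P$ with $f^{-1}W\subset W'$. The map $1_U\times f$ is a regular immersion, its graph, followed by a smooth projection. Let $\Phi$ be either of the following contravariant functors.

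**Cycles.** Here $\Phi(P,W)$ is the group of $(d+|P|)$-cycles on $W$. Since $W$ is small, it equals $\mathrm{CH}_{d+|P|}(W)$. Functoriality is given by refined Gysin maps for local complete intersection morphisms [St, Chapter "Chow Homology and Chern Classes"]. These maps compose, commute with one another and with proper pushforward, and extend flat pullback and intersection with Cartier divisors.

**$G$-theory.** Here
$$\Phi(P,W)=G(W)=\operatorname{fib}\big(G(U\times P)\to G((U\times P)\setminus W)\big).$$
Functoriality is given by pullback along maps of finite Tor-dimension [Qu, TT].

By filtered colimits, $\Phi$ extends to pairs $(P,\mathcal W)$ in which $\mathcal W$ is a set of small closed subsets stable under finite unions.

### 2.3. Families

A *family* $\mathcal A$ on $U\times B$ consists of sets $\mathcal A_n$ of admissible subsets of $U\times B\times\Delta^n$, stable under finite unions and under pullback by face maps. A *pair* $\mathfrak p=(\mathcal A,\mathcal E)$ consists of two families $\mathcal E\subset\mathcal A$.

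Let $\mathbf I$ be the category of the ordered sets $[n]$ and increasing injections. Let $\mathbf I_N$ be its full subcategory on $n\le N$. Put
$$\Phi_n(\mathfrak p)=\operatorname{cofib}\big(\Phi(B\times\Delta^n,\mathcal E_n)\to\Phi(B\times\Delta^n,\mathcal A_n)\big),$$
$$\Phi^{\le N}(\mathfrak p)=\operatorname*{colim}_{\mathbf I_N^{op}}\Phi_n(\mathfrak p),\qquad \Phi(\mathfrak p)=\operatorname*{colim}_{\mathbf I^{op}}\Phi_n(\mathfrak p)=\operatorname*{colim}_N\Phi^{\le N}(\mathfrak p).$$

Let $\mathfrak q_B$ be the pair in which $\mathcal A$ consists of all admissible sets, and $\mathcal E$ of those whose closure in $X\times B\times\Delta^n$ is admissible. Write $\mathfrak q$ when $B=\operatorname{Spec}\mathbb Z$. Let $B\times\mathfrak q\subset\mathfrak q_B$ be the pair of sets pulled back from $\mathfrak q$.

**Theorem 2.1.** For both functors, $\Phi(\mathfrak q)=0$.

For cycles, $\Phi(\mathfrak q)$ is the cokernel of $z_d(X,\bullet)\to z_d(U,\bullet)$. The kernel of this map is $z_d(Z,\bullet)$. So Theorem 2.1 gives the simplicial part of Theorem A. We prove it in §§3–6.

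## 3. Specialization and acyclic carriers

**Lemma 3.1.** For every affine space $B$, pullback $\pi_*\Phi(\mathfrak q)\to\pi_*\Phi(\mathfrak q_B)$ is injective.

*Proof.* By induction, replacing $(X,d)$ by $(X\times\mathbb A^1,d+1)$, we may assume $B=\operatorname{Spec}\mathbb Z[T]$.

Let $g\in\mathbb Z[T]$ be monic and nonconstant. Call an admissible set $W$, over $X$ or $U$, *$g$-good* if its intersection with $\{g=0\}\times F$ has dimension at most $d+|F|$ for every face $F$. Let $\mathfrak q_g\subset\mathfrak q_B$ consist of the $g$-good sets, and of the sets with $g$-good closure. It contains $B\times\mathfrak q$.

The scheme $\{g=0\}$ is finite and free over $\mathbb Z$. Intersecting with it and pushing forward commutes with face maps, and takes $g$-good supports to admissible ones. This gives a map $\Phi(\mathfrak q_g)\to\Phi(\mathfrak q)$. Its composite with pullback is multiplication by $\deg g$. For $G$-theory this is because the composite is induced by $\mathcal F\mapsto\mathcal F\otimes_{\mathbb Z}\mathbb Z[T]/(g)\cong\mathcal F^{\oplus\deg g}$.

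Suppose that $\alpha$ dies in $\Phi(\mathfrak q_B)$. Then it dies in $\Phi(\mathfrak p)$ for a pair $\mathfrak p$ generated by $B\times\mathfrak q$ and finitely many further sets. The intersections of these sets, and of their closures, with the faces have finitely many generic points $\xi$. Let $\tau_\xi\in\kappa(\xi)$ be the value of $T$.

Choose a monic nonconstant $h\in\mathbb Z[T]$ vanishing at every $\tau_\xi$ that is a root of some monic integer polynomial. Neither $g=h+1$ nor $g=Th+1$ vanishes at any $\tau_\xi$. So $\mathfrak p\subset\mathfrak q_g$ for both choices. Thus $\alpha$ is killed by $\deg h$ and by $\deg h+1$. ∎

An *operator system* of height $N$ is a functor $[n]\mapsto\mathsf K^n$ from $\mathbf I_N$ to semi-simplicial sets, together with a $B$-morphism
$$\sigma:B\times\Delta^m\to B\times\Delta^n$$
for each $\sigma\in\mathsf K^n_m$, compatibly with face maps in source and target.

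The system is *acyclic* if every $\mathsf K^n$ has the integral homology of a point. It *carries* a family $\mathcal A$ to $\mathcal A'$ if $\sigma^{-1}W\in\mathcal A'_m$ for all $\sigma\in\mathsf K^n_m$ and $W\in\mathcal A_n$. For pairs we require this of both members. The face inclusions form an acyclic system $\mathsf D$.

**Lemma 3.2.** Let $\mathfrak p_1,\mathfrak p_2\subset\mathfrak p_3$ be pairs on $U\times B$. Let $\mathsf K$ be an acyclic system of height $N$ containing $\mathsf D$ and an acyclic subsystem $\mathsf K'$. Suppose that $\mathsf K$ carries $\mathfrak p_1$ to $\mathfrak p_3$, and that $\mathsf K'$ carries $\mathfrak p_1$ to $\mathfrak p_2$. Then the natural map $\Phi^{\le N}(\mathfrak p_1)\to\Phi(\mathfrak p_3)$ factors up to homotopy through $\Phi(\mathfrak p_2)\to\Phi(\mathfrak p_3)$.

*Proof.* Let $\mathcal T(\mathsf K)$ be the category of triples $(m,n,\sigma\in\mathsf K^n_m)$. A morphism $(m',n',\sigma')\to(m,n,\sigma)$ is a pair $\beta:[m']\to[m]$, $\alpha:[n']\to[n]$ with $\beta^*\sigma=\alpha_*\sigma'$. Let $p:\mathcal T(\mathsf K)\to\mathbf I_N$ send a triple to $[n]$.

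We claim that for every presheaf of spectra $H$ on $\mathbf I_N$, the map
$$\operatorname*{colim}_{\mathcal T(\mathsf K)^{op}}p^*H\longrightarrow\operatorname*{colim}_{\mathbf I_N^{op}}H$$
is an equivalence. Both sides preserve colimits and shifts, so we may take $H=\Sigma^\infty_+\operatorname{Hom}(-,[n])$. The map is then $\Sigma^\infty_+|p/[n]|\to\mathbb S$. The inclusion of the category of simplices of $\mathsf K^n$ into the comma category $p/[n]$ has the left adjoint $(\sigma',\alpha)\mapsto\alpha_*\sigma'$. So $|p/[n]|\simeq|\mathsf K^n|$, and the claim follows from acyclicity.

The pullbacks $\sigma^*:\Phi_n(\mathfrak p_1)\to\Phi_m(\mathfrak p_3)$ are natural on $\mathcal T(\mathsf K)$. They give
$$\Phi^{\le N}(\mathfrak p_1)\xleftarrow{\ \sim\ }\operatorname*{colim}_{\mathcal T(\mathsf K)^{op}}\Phi_n(\mathfrak p_1)\longrightarrow\Phi(\mathfrak p_3).$$
By the claim, the resulting homotopy class does not change when $\mathsf K$ is replaced by an acyclic subsystem. For $\mathsf D$ it is the natural map, since each $\sigma$ is then itself a morphism $[m]\to[n]$ of $\mathbf I$, naturally in the triple. For $\mathsf K'$ it factors through $\Phi(\mathfrak p_2)$. ∎

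## 4. Gröbner degenerations

Let $R$ be a Noetherian ring and $u\in\mathbb Z^\nu$. For $0\ne f\in R[y_1,\dots,y_\nu]$, let $\operatorname{in}_u f$ be the sum of the terms of least $u$-weight. For an ideal $I$, let $\operatorname{in}_uI$ be the ideal generated by the $\operatorname{in}_uf$ with $0\ne f\in I$.

**Lemma 4.1.** There is a finite set $\mathcal G\subset I\setminus\{0\}$ such that, for every $u$, the elements $\operatorname{in}_ug$ with $g\in\mathcal G$ generate $\operatorname{in}_uI$.

*Proof.* We adapt the compactness proof of the existence of universal Gröbner bases [Si].

Add a variable $y_0$ of weight $0$. Let $I^h$ be spanned by the homogeneous forms $f$ with $f(1,y)\in I$. Setting $y_0=1$ maps these forms onto $I$ and commutes with $\operatorname{in}_u$. So it suffices to treat forms in $I^h$.

The translation-invariant total orders on $\mathbb Z^{\nu+1}$ form a closed, hence compact, subset of $\{0,1\}^{\mathbb Z^{\nu+1}}$. For such an order $<$, call a finite set $\mathcal G$ of nonzero forms in $I^h$ a *$<$-basis* if every nonzero form $f\in I^h$ can be written as
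$$f=\sum_j r_jy^{\beta_j}g_j,\qquad r_j\in R,\ g_j\in\mathcal G,\tag{4.1}$$
where no $y^{\beta_j}g_j$ involves a monomial smaller than the least monomial of $f$.

Fix $<$. Let $\mathfrak a$ be the ideal generated by the least terms, with their coefficients, of the forms in $I^h$. Choose a finite $\mathcal G$ whose least terms generate $\mathfrak a$. The orders $<'$ that select the same least terms on $\mathcal G$ form an open neighbourhood of $<$. We claim that $\mathcal G$ is a $<'$-basis for each of them.

Divide a form $f\in I^h$ as follows. If its $<'$-least term lies in $\mathfrak a$, cancel that term by subtracting an $R$-linear combination of forms $y^\beta g$ with the same least monomial. Otherwise move that term to a remainder. The process stops, since there are finitely many monomials of each degree. The remainder is a form in $I^h$ with no nonzero term in $\mathfrak a$. It is zero, since otherwise its $<$-least term would lie in $\mathfrak a$. This proves the claim.

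By compactness, a single finite $\mathcal G$ is a basis for all orders. Given $u$, choose an order refining the $u$-weight. Taking the part of (4.1) whose weight is that of $\operatorname{in}_uf$ expresses $\operatorname{in}_uf$ in terms of the $\operatorname{in}_ug$. ∎

**Definition.** Let $L\ge0$. A sequence $w_1,\dots,w_m\in\mathbb Z^r$ is **$L$-coherent** if no integral linear form $\ell$ with $\sum_i|\ell_i|\le L$ is positive on one $w_k$ and negative on another.

For $s\in\mathbb G_m^m$, write $s^w=\prod_k s_k^{w_k}\in\mathbb G_m^r$.

**Proposition 4.2.** Let $\mathbb G_m^r$ act diagonally on $B=\mathbb A^\nu$, and let $Y\subset X\times B$ be closed and small. There is an $L$ such that, for every $m$ and every $L$-coherent sequence $w_1,\dots,w_m$, the closure of
$$\{(x,b,s)\in X\times B\times\mathbb G_m^m:\ (x,s^w\cdot b)\in Y\}$$
in $X\times B\times\mathbb A^m$ is uniform.

*Proof.* Using a finite affine cover, we may assume $X=\operatorname{Spec}R$. Let $I$ be the ideal of $Y$. A cocharacter $u\in\mathbb Z^r$ gives weights to the variables, and we use these to define $\operatorname{in}_u$.

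*Step 1: $Y_u=V(\operatorname{in}_uI)$ is small for every $u$.* Let $C\subset X\times B\times\mathbb A^1$ be the closure of
$$\{(x,b,t):t\ne0,\ (x,t^u\cdot b)\in Y\}\cong Y\times\mathbb G_m.$$
No generic point of $C$ lies in $\{t=0\}$. Hence $\dim(C\cap\{t=0\})\le\dim Y$.

The set $C$ is defined by the ideal
$$R[y,t]\cap\big(f(t^u\cdot y):f\in I\big)R[y,t^{\pm1}].$$
This ideal is homogeneous when $t$ has weight $-1$. For a homogeneous element $h$ of it, $h(y,1)$ lies in $I$, and $h(y,0)$ is either $0$ or $\operatorname{in}_uh(y,1)$. Therefore $Y_u\times\{0\}\subset C$, and $Y_u$ is small.

*Step 2: equations for the closure.* Take $\mathcal G$ as in Lemma 4.1. Decompose each $g\in\mathcal G$ into nonzero eigenvectors, $g=\sum_\chi g_\chi$ with $\chi\in\mathbb Z^r$. Let $L$ bound $\sum_i|\chi_i-\chi_i'|$ whenever $\chi$ and $\chi'$ occur in the same $g$.

Let $w$ be $L$-coherent. For $\chi,\chi'$ occurring in $g$, the numbers $\langle w_k,\chi-\chi'\rangle$ are all $\ge0$ or all $\le0$. So some $\chi_0$ occurring in $g$ minimizes every $\langle w_k,-\rangle$ simultaneously. Then
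$$\tilde g(y,s)=\sum_\chi\Big(\prod_ks_k^{\langle w_k,\chi-\chi_0\rangle}\Big)g_\chi(y)$$
is a polynomial. Over the torus it is a unit times $g(s^w\cdot y)$, so it vanishes on the closure in question.

*Step 3: fibres.* Let $(x,s)$ be a field-valued point of $X\times\mathbb A^m$. Put $u=\sum_{s_k=0}w_k$. Let $s'$ be obtained from $s$ by replacing its zero coordinates by $1$.

The term indexed by $\chi$ in $\tilde g$ has nonzero coefficient at $s$ exactly when $\langle u,\chi-\chi_0\rangle=0$. So $\tilde g(y,s)$ is a nonzero scalar times $(\operatorname{in}_ug)(s'^w\cdot y)$. By Lemma 4.1, the fibre over $(x,s)$ lies in a torus translate of the fibre of $Y_u$ over $x$. By Step 1 it has codimension at least $\gamma(x)$. ∎

## 5. Monomial simplices

Identify $\Delta^r$ with $\mathbb A^r$ by the coordinates
$$a_i=t_i+\dots+t_r,\qquad 1\le i\le r.$$
In these coordinates the first coface map inserts a $1$ at the start, the last appends a $0$, and each of the others repeats a coordinate.

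A *monomial simplex* is a map $\mu:\Delta^m=\mathbb A^m\to\mathbb A^r=\Delta^r$ whose coordinates are monic monomials or zero. We write $\mu=(J;w_1,\dots,w_m)$, where $J\subset\{1,\dots,r\}$ is the set of nonzero coordinates, $w_k\in\mathbb N^J\subset\mathbb Z^r$, and
$$\mu(s)_i=\prod_ks_k^{w_{k,i}}\qquad(i\in J).$$
Its faces are
$$\begin{aligned}
d_0\mu&=(J;w_2,\dots,w_m),\\
d_k\mu&=(J;w_1,\dots,w_k+w_{k+1},\dots,w_m)\qquad(0<k<m),\\
d_m\mu&=(J';w_1|_{J'},\dots,w_{m-1}|_{J'}),\qquad J'=\{i\in J:w_{m,i}=0\}.
\end{aligned}$$

Let $\mathsf M_L^r$ consist of the monomial simplices for which $w_1,\dots,w_m$ is $L$-coherent. Coherence is preserved by deleting a vector and by replacing two vectors by their sum. It is also preserved if, in all vectors at once, we set a coordinate to zero, repeat a coordinate, or insert a zero coordinate.

So $\mathsf M_L$ is stable under face maps in source and target. Acting by $1_B\times\mu$, it gives an operator system of any height. The system $\mathsf M_0$ consists of all monomial simplices. It contains $\mathsf D$ and every $\mathsf M_L$.

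**Proposition 5.1.** For all $L,r\ge0$, the semi-simplicial set $\mathsf M_L^r$ has the homology of a point.

*Proof.* Filter its chain complex by $|J|$. The graded pieces are direct sums of complexes indexed by the subsets $J$. For $J=\emptyset$ there is one simplex in each degree, and the homology is that of a point. We show that the other pieces are exact.

Let $\Gamma\subset\mathbb N^J$ be a submonoid and $\mathcal H$ a finite set of integral linear forms. Define $C_{\mathcal H}(\Gamma)$ to be free, in degree $m$, on the sequences in $\Gamma^m$ on which no form in $\mathcal H$ takes both signs. Its differential is
$$\partial(w_1,\dots,w_m)=(w_2,\dots,w_m)+\sum_{k=1}^{m-1}(-1)^k(\dots,w_k+w_{k+1},\dots)+(-1)^m\epsilon(w_m)(w_1,\dots,w_{m-1}),$$
where $\epsilon(0)=1$ and $\epsilon(w)=0$ for $w\ne0$. The piece indexed by $J$ is $C_{\mathcal H}(\mathbb N^J)$, with $\mathcal H$ the set of forms of norm at most $L$. We prove by induction on $|\mathcal H|$ that $C_{\mathcal H}(\Gamma)$ is exact whenever $\Gamma\ne0$.

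If $\mathcal H=\emptyset$, this is the bar complex computing $\operatorname{Tor}^{\mathbb Z[\Gamma]}(\mathbb Z_1,\mathbb Z_\epsilon)$. Here $\Gamma$ acts trivially on $\mathbb Z_1$ and through $\epsilon$ on $\mathbb Z_\epsilon$. A nonzero element of $\Gamma$ acts on Tor both as $1$ and as $0$. So Tor vanishes.

Now let $\mathcal H=\mathcal H'\sqcup\{\ell\}$. If $\ell$ does not take both signs on $\Gamma$, then $C_{\mathcal H}(\Gamma)=C_{\mathcal H'}(\Gamma)$. Otherwise let $\Gamma^+,\Gamma^-,\Gamma^0$ be the submonoids on which $\ell\ge0$, $\ell\le0$ and $\ell=0$. All three are nonzero: if $\ell(w)>0>\ell(w')$, then $\ell(w)w'-\ell(w')w$ is a nonzero element of $\Gamma^0$. The exact sequence
$$0\to C_{\mathcal H'}(\Gamma^0)\to C_{\mathcal H'}(\Gamma^+)\oplus C_{\mathcal H'}(\Gamma^-)\to C_{\mathcal H}(\Gamma)\to0$$
completes the induction. ∎

## 6. Proof of Theorem 2.1

### 6.1. The universal barycentric subdivision

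Fix $N$ and put $B=\prod_{j=0}^N\Delta^j$. For $n\le N$ and nonempty $S\subset[n]$, let $\Delta^S\subset\Delta^n$ be the corresponding face. Its *universal barycentre* is the map
$$b_S:B\to\Delta^{|S|-1}\cong\Delta^S,$$
the projection followed by the order-preserving identification.

Let $\mathsf K^n$ consist of the nonempty sequences
$$(i_0<\dots<i_k;\ S_0\subsetneq\dots\subsetneq S_r)$$
of elements and nonempty subsets of $[n]$ such that every $S_j$ contains $i_0,\dots,i_k$. Either part may be empty. Faces are given by deleting an entry.

To such a sequence attach the affine-linear simplex over $B$ whose vertices are the vertices $i_0,\dots,i_k$ of $\Delta^n$, followed by $b_{S_0},\dots,b_{S_r}$. This defines an operator system $\mathsf K$ of height $N$.

The sequences with empty second part form $\mathsf D$. Those with empty first part form a subsystem $\mathsf K'$. Both $\mathsf K^n$ and $\mathsf K'^n$ are cones with apex $S=[n]$, so both systems are acyclic.

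**Lemma 6.1.** Let $W\subset X\times\Delta^n$ be admissible and $\sigma\in\mathsf K^n_m$. Then $\sigma^{-1}(B\times W)$ is admissible. It is uniform if $\sigma\in\mathsf K'$. The same holds over $U$.

*Proof.* Let $(x,s)$ be a field-valued point of $X\times\Delta^m$. Suppose that $s$ has nonzero barycentric coordinate at some vertex $S_j$, and take $j$ maximal. All the other vertices that contribute lie in $\Delta^{S_j}$ and do not depend on the factor $\Delta^{|S_j|-1}$ of $B$. So $\sigma(-,s)$ is an affine-linear surjection from $B$ onto $\Delta^{S_j}$. As $W$ is admissible, the fibre over $(x,s)$ has codimension at least $\gamma(x)$.

For $\sigma\in\mathsf K'$ this covers every $s$. In general the remaining $s$ form the face spanned by $i_0,\dots,i_k$, on which $\sigma$ is a face inclusion. Thus $\sigma^{-1}(B\times W)$ is small. The faces of $\sigma$ also lie in $\mathsf K$, so this set is admissible. ∎

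### 6.2. Closures after monomial subdivision

Define two kinds of families on $U\times B$.

- $\mathcal W$ consists of the closed sets whose closure over $X$ is uniform.
- $\mathcal V^L$ consists of the uniform $V\subset U\times B\times\Delta^r$ such that $\mu^{-1}V\in\mathcal W$ for every $\mu\in\mathsf M_L^r$.

The family $\mathcal W$ is stable under pullback by all maps $\Delta^m\to\Delta^r$, because the closure of a preimage lies in the preimage of the closure. Each $\mathcal V^L$ is a family, because $\mathsf M_L$ is stable under face maps of the target. We have $\mathcal W\subset\mathcal V^L\subset\mathcal V^{L+1}$. Put $\mathcal V=\bigcup_L\mathcal V^L$. Then $(\mathcal V,\mathcal W)\subset\mathfrak q_B$.

**Lemma 6.2.** The system $\mathsf K'$ carries $B\times\mathfrak q$ to $(\mathcal V,\mathcal W)$.

*Proof.* Let $\sigma=(S_0\subsetneq\dots\subsetneq S_r)$, let $W\subset U\times\Delta^n$ be admissible, and put $V=\sigma^{-1}(B\times W)$. If the closure of $W$ is admissible, then $V\in\mathcal W$ by Lemma 6.1 over $X$. In general $V$ is uniform by Lemma 6.1 over $U$. We must find $L$ with $V\in\mathcal V^L$.

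Put $e_i=b_{S_i}-b_{S_{i-1}}$, a vector parallel to $\Delta^{S_i}$. The sets $S_i$ have distinct cardinalities, so the $b_{S_i}$ are distinct factors of $B$. We may therefore use $(b',e_1,\dots,e_r)$ as coordinates on $B$, where $b'$ consists of $b_{S_0}$ and the unused factors.

Let the multiplicative monoid $\mathbb A^r$ act on $B$ by
$$a\cdot(b',e_1,\dots,e_r)=(b',a_1e_1,\dots,a_re_r).$$
In the coordinates of §5, the $\Delta^n$-component of $\sigma$ is
$$\sigma(b,a)=b_{S_0}+\sum_{i=1}^ra_ie_i=b_{S_r}(a\cdot b).\tag{6.1}$$

For $J\subset\{1,\dots,r\}$, let $1_J\in\mathbb A^r(\mathbb Z)$ be the indicator vector. Let $V_J\subset U\times B$ be the fibre of $V$ over $1_J$. It is small because $V$ is uniform. Hence its closure $Y_J\subset X\times B$ is small. Choose $L$ so that Proposition 4.2 holds for all the $Y_J$.

Let $\mu=(J;w_1,\dots,w_m)\in\mathsf M_L^r$. Partition $\mathbb A^m$ into the tori
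$$O_E=\{s:\ s_k\ne0\iff k\in E\},\qquad E\subset\{1,\dots,m\}.$$
Put $J_E=\{i\in J:w_{k,i}=0\text{ for all }k\notin E\}$ and $w'=(w_k|_{J_E})_{k\in E}$. The sequence $w'$ is $L$-coherent, and $\mu(s)=1_{J_E}\cdot s^{w'}$ on $O_E$. By (6.1), the part of $\mu^{-1}V$ over $O_E$ is
$$\{(x,b,s):\ (x,s^{w'}\cdot b)\in V_{J_E}\}.$$
Its closure in $X\times B\times\overline{O_E}$ is uniform, by Proposition 4.2 applied to $Y_{J_E}$. The closure of $\mu^{-1}V$ is the union of these finitely many closures. So $\mu^{-1}V\in\mathcal W$. ∎

### 6.3. Conclusion

Let $\alpha\in\pi_i\Phi(\mathfrak q)$. It comes from $\Phi^{\le N}(\mathfrak q)$ for some $N$. Take $B$ as in §6.1, and let $\alpha_B\in\pi_i\Phi(\mathfrak q_B)$ be the pullback of $\alpha$. It comes from $\Phi^{\le N}(B\times\mathfrak q)$.

By Lemmas 6.1 and 6.2, we can apply Lemma 3.2 to $\mathsf K'\subset\mathsf K$ and the pairs
$$\mathfrak p_1=B\times\mathfrak q,\qquad\mathfrak p_2=(\mathcal V,\mathcal W),\qquad\mathfrak p_3=\mathfrak q_B.$$
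So $\alpha_B$ comes from $\Phi(\mathcal V,\mathcal W)$. It therefore comes from $\Phi^{\le N'}(\mathcal V^L,\mathcal W)$ for some $N'$ and $L$.

Now apply Lemma 3.2 in height $N'$ to $\mathsf M_L\subset\mathsf M_0$ and the pairs
$$\mathfrak p_1=(\mathcal V^L,\mathcal W),\qquad\mathfrak p_2=(\mathcal W,\mathcal W),\qquad\mathfrak p_3=\mathfrak q_B.$$
Both systems are acyclic by Proposition 5.1. The system $\mathsf M_0$ carries $\mathfrak p_1$ to $\mathfrak p_3$ because uniformity is stable under pullback. The system $\mathsf M_L$ carries $\mathfrak p_1$ to $\mathfrak p_2$ by definition.

Since $\Phi(\mathcal W,\mathcal W)=0$, we get $\alpha_B=0$. Lemma 3.1 gives $\alpha=0$. ∎

## 7. Homotopy invariance and the cubical complex

Let $P$ be an affine space. Let $\mathcal C$ be a finite set of affine-linear subspaces of $P$ over $\mathbb Z$, with $P\in\mathcal C$. Let
$$z_{\mathcal C}(X\times P,\bullet)\subset z_{d+|P|}(X\times P,\bullet)$$
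consist of the cycles whose support meets $X\times C\times F$ in a small set, for every $C\in\mathcal C$ and every face $F$. Define the cubical version in the same way. The quotient of a cubical abelian group by its degenerate part is a functorial direct summand, so forming it is exact.

**Proposition 7.1.** Flat pullback $z_d(X,\bullet)\to z_{\mathcal C}(X\times P,\bullet)$ is a quasi-isomorphism, in both the simplicial and the cubical versions.

*Proof.* The map is injective. Let $Q(X)$ be its cokernel, and define $Q(X\times B)$ using $d+|B|$ in place of $d$. The proof of Lemma 3.1, with the sets $C\times F$ in place of the faces, shows that $H_*Q(X)\to H_*Q(X\times B)$ is injective. We show that this map is zero for $B=P$.

Consider
$$h:B\times P\times\mathbb A^1\to P,\qquad h(b,p,t)=(1-t)p+tb.$$
Pull back cycles along $h$. In the cubical case use $t$ as an extra coordinate. In the simplicial case use the standard triangulation of $\Delta^n\times\mathbb A^1$.

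We check the dimension conditions for a support $W$. A face $F'$ of the new cube or simplex maps linearly onto a face $F$ of the old one. Where $t\ne0$, the induced map $B\times C\times F'\to P\times F$ is smooth, so the preimage of $W$ is small there. Where $t=0$, the preimage lies in the preimage of $W\cap(X\times C\times F)$ under the smooth projection $B\times C\times F'\to C\times F$. This is also small.

We obtain a chain homotopy that preserves the subcomplexes of cycles constant along $P$. At $t=0$ it gives pullback to $X\times B$. At $t=1$ it gives cycles constant along $P$. So $Q(X)\to Q(X\times B)$ is null-homotopic. ∎

*End of the proof of Theorem A.* We use Levine's double complex [Le94, §4]. Let $E_{m,n}$ be the group of $(d+m+n)$-cycles on $X\times\square^m\times\Delta^n$ meeting all products of faces properly, modulo cubically degenerate cycles.

Apply the cubical case of Proposition 7.1 with $P=\Delta^n$ and $\mathcal C$ its set of faces. It shows that $[n]\mapsto H_*(E_{\bullet,n})$ is constant. So $z_d^\square(X,\bullet)=E_{\bullet,0}\to\operatorname{Tot}E$ is a quasi-isomorphism.

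Next apply the simplicial case with $P=\square^m$. Before dividing by degenerate cycles, the homology in the simplicial direction is a constant cubical group. Hence $E_{m,\bullet}$ is exact for $m>0$. So $z_d(X,\bullet)=E_{0,\bullet}\to\operatorname{Tot}E$ is also a quasi-isomorphism.

Both maps commute with closed pushforward and open restriction. Cubical localization therefore follows from simplicial localization. ∎

## 8. Applications

From now on $X$ has finite Krull dimension, so $\delta$ is bounded.

### Proof of Corollary B

Let $Y$ be étale and of finite type over $X$. Let $Y'\to Y$ be an étale map of finite type that is an isomorphism over a reduced closed subscheme $Z\subset Y$. By Theorem A, the homotopy fibres of $z_d(Y)\to z_d(Y\setminus Z)$ and $z_d(Y')\to z_d(Y'\setminus Z)$ are both $z_d(Z)$.

So $z_d$ takes Zariski squares and elementary Nisnevich squares to homotopy cartesian squares. It also vanishes on the empty scheme. On a Noetherian scheme of finite dimension, such a presheaf of complexes computes its own Zariski and Nisnevich hypercohomology [BG], [MV, §3.1]. ∎

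### Proof of Theorem C

Following [FS, Le01], put
$$G_{(d)}(X)=\operatorname*{colim}_{[n]\in\mathbf I^{op}}\ \operatorname*{colim}_{W}\ G(W),$$
where $W\subset X\times\Delta^n$ runs over the sets admissible for $d$.

For $d\ge\max\delta$ every closed set is admissible. Then $G_{(d)}(X)\simeq G(X)$ by homotopy invariance of $G$-theory. For $d+n<\min\delta$ only the empty set is admissible. So $G_{(d)}(X)$ is $(\min\delta-d)$-connective. The tower $G_{(d)}(X)$ thus gives a strongly convergent spectral sequence, and it remains to identify its layers.

Taking lengths at the points of dimension $d+n$ gives maps $G(W)\to G_0(W)\to z_d(X,n)$. They commute with face maps, as one checks on structure sheaves of integral subschemes. They vanish on supports admissible for $d-1$. Since the sources are connective and the targets are discrete, they induce a canonical map
$$\mathrm{cl}:G_{(d)}(X)/G_{(d-1)}(X)\longrightarrow z_d(X,\bullet).$$
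For the spectrum of a field, $\mathrm{cl}$ is an equivalence. This is due to Friedlander and Suslin [FS], building on work of Bloch and Lichtenbaum. Levine gave another proof in [Le08].

Quillen's localization theorem identifies the cofibre of $G_{(d)}(Z)\to G_{(d)}(X)$ with the colimit of the $G(W)$ over those $W\subset U\times\Delta^n$ whose closure is admissible. So Theorem 2.1 gives a cofibre sequence
$$G_{(d)}(Z)\to G_{(d)}(X)\to G_{(d)}(U).$$

Let $Y\subset X$ be closed, and let $\eta$ be a generic point of $Y$. The closure of an admissible set over $\eta$ is admissible over some neighbourhood of $\eta$ in $Y$. Indeed, one shrinks $Y$ to remove the finitely many components of its face intersections that do not lie over $\eta$ generically. Passing to the limit in the localization sequences therefore gives a cofibre sequence
$$\operatorname*{colim}_{Y'}z_d(Y')\to z_d(Y)\to z^{\delta(\eta)-d}(\operatorname{Spec}\kappa(\eta)),\tag{8.1}$$
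where $Y'$ runs over the closed subsets of $Y$ not containing $\eta$. By continuity of $G$-theory there is a compatible sequence for $G_{(d)}$. Noetherian induction on $Y$ now shows that $\mathrm{cl}$ is an equivalence. ∎

### Proof of Theorem D(1)

By Riou [Ri, §5.3], the presheaf of spectra $K_{\mathbb Q}$ on smooth $X$-schemes splits as $\bigoplus_iK^{(i)}$, where the Adams operation $\psi^k$ acts on $K^{(i)}$ by $k^i$. Since $X\times\Delta^n$ is regular, $G(W)$ is its $K$-theory with support in $W$. So the tower $G_{(-q)}(X)_{\mathbb Q}$ splits as a sum of towers $F^qK^{(i)}$.

Let $w\in X\times\Delta^n$ have codimension $q$. The Grothendieck group of its local ring with support at $w$ is generated by a Koszul complex on $q$ elements, which has weight $q$ [GS]. So for $i\ne q$, the map $\mathrm{cl}$ vanishes on $\pi_0$ of $\operatorname{gr}^qK^{(i)}$ in each simplicial degree. It is therefore null on that summand.

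As $\mathrm{cl}$ is an equivalence, we get $\operatorname{gr}^qK^{(i)}=0$ for $i\neq q$, and $\operatorname{gr}^qK^{(q)}\simeq z^q(X,\bullet)_{\mathbb Q}$. The connectivity of $F^jK^{(q)}$ tends to infinity with $j$. Hence $K^{(q)}(X)\simeq z^q(X,\bullet)_{\mathbb Q}$. ∎

### Proof of Theorem D(2) and (3)

We use three known results.

- **Absolute purity** (Gabber; [ILO, Exp. XVI]). If $A$ is a regular local ring of dimension $e$ with closed point $x$, and $m$ is invertible in $A$, then the Gysin map is an isomorphism $R\Gamma(\kappa(x),\mu_m^{\otimes(q-e)})[-2e]\simeq R\Gamma_x(A,\mu_m^{\otimes q})$. Gysin maps are transitive.
- **Beilinson–Lichtenbaum for fields** [GL01, Vo]. If $m$ is invertible in a field $k$, the cycle map identifies $(z^j(k,\bullet)/m)[-2j]$ with $\tau^{\le j}R\Gamma(k,\mu_m^{\otimes j})$.
- **Geisser–Levine** [GL00]. If $k$ has characteristic $p$, then $H^i(k,\mathbb Z/p^r(j))=0$ for $i\ne j$.

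Suppose that $m$ is invertible on $X$. We construct the cycle map as in [GL01]. Let $W\subset X\times\Delta^n$ be admissible for $d=-q$. By purity and the coniveau filtration, $R\Gamma_W(X\times\Delta^n,\mu_m^{\otimes q})$ lies in degrees at least $2q$. Its cohomology in degree $2q$ is the group of codimension-$q$ cycles supported on $W$, modulo $m$.

This identification commutes with face maps. That is clear for $q=0$. For $q>0$, consider the Chern class with supports $c_q:G_0(W)\to H_W^{2q}$ [Gi], which commutes with pullback. It equals $(-1)^{q-1}(q-1)!\cdot\mathrm{cl}$, as one checks on Koszul complexes at the generic points. The map $\mathrm{cl}$ is onto the cycles supported on $W$ and commutes with faces. So $(q-1)!$ kills the discrepancy, compatibly modulo all powers of $m$. The inverse limit of the target groups is torsion-free, so the discrepancy is zero.

Homotopy invariance of étale cohomology now gives maps
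$$(z_{-q}(Y,\bullet)/m)[-2q]\longrightarrow R\Gamma_Y(X,\mu_m^{\otimes q})$$
for closed $Y\subset X$. They are natural in $Y$ and for restriction to open subsets, hence compatible with (8.1).

At a point $\eta$ of codimension $e$, purity and transitivity identify the induced map with the weight $q-e$ cycle map of $\kappa(\eta)$, shifted by $[-2e]$. Its cone lies in degrees at least $q+e+1$. By (8.1) and Noetherian induction, the cone for $Y=X$ lies in degrees at least $q+1$. This proves (2).

For (3), let $Y=\{p=0\}$. A point of $Y$ has characteristic $p$ and codimension $e\ge1$. By Geisser–Levine, it contributes to $(z_{-q}(Y,\bullet)/p^r)[-2q]$ only in degree $q+e$. By (8.1), this complex lies in degrees at least $q+1$. Theorem A then shows that
$$H^i(X,\mathbb Z/p^r(q))\to H^i(X[1/p],\mathbb Z/p^r(q))$$
is bijective for $i\le q-1$ and injective for $i=q$. Now apply (2) to $X[1/p]$. ∎

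## References

- [BEM] T. Bachmann, E. Elmanto, M. Morrow, *$\mathbb A^1$-invariant motivic cohomology of schemes*, arXiv:2508.09915.
- [Bl86] S. Bloch, *Algebraic cycles and higher K-theory*, Adv. Math. 61 (1986).
- [Bl94] S. Bloch, *The moving lemma for higher Chow groups*, J. Algebraic Geom. 3 (1994).
- [Bo] T. Bouis, *Motivic cohomology of mixed characteristic schemes*, arXiv:2412.06635.
- [BG] K. Brown, S. Gersten, *Algebraic K-theory as generalized sheaf cohomology*, Lecture Notes in Math. 341 (1973).
- [FS] E. Friedlander, A. Suslin, *The spectral sequence relating algebraic K-theory to motivic cohomology*, Ann. Sci. ÉNS 35 (2002).
- [FV] E. Friedlander, V. Voevodsky, *Bivariant cycle cohomology*, Ann. of Math. Stud. 143 (2000).
- [Ge] T. Geisser, *Motivic cohomology over Dedekind rings*, Math. Z. 248 (2004).
- [GL00] T. Geisser, M. Levine, *The K-theory of fields in characteristic p*, Invent. Math. 139 (2000).
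- [GL01] T. Geisser, M. Levine, *The Bloch–Kato conjecture and a theorem of Suslin–Voevodsky*, J. Reine Angew. Math. 530 (2001).
- [Gi] H. Gillet, *Riemann–Roch theorems for higher algebraic K-theory*, Adv. Math. 40 (1981).
- [GS] H. Gillet, C. Soulé, *Intersection theory using Adams operations*, Invent. Math. 90 (1987).
- [ILO] L. Illusie, Y. Laszlo, F. Orgogozo (eds.), *Travaux de Gabber sur l'uniformisation locale et la cohomologie étale des schémas quasi-excellents*, Astérisque 363–364 (2014).
- [Le94] M. Levine, *Bloch's higher Chow groups revisited*, Astérisque 226 (1994).
- [Le01] M. Levine, *Techniques of localization in the theory of algebraic cycles*, J. Algebraic Geom. 10 (2001).
- [Le08] M. Levine, *The homotopy coniveau tower*, J. Topol. 1 (2008).
- [MV] F. Morel, V. Voevodsky, *$\mathbb A^1$-homotopy theory of schemes*, Publ. Math. IHÉS 90 (1999).
- [Pa] J. Park, *On localization for cubical higher Chow groups*, arXiv:2108.13561.
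- [Qu] D. Quillen, *Higher algebraic K-theory I*, Lecture Notes in Math. 341 (1973).
- [Ri] J. Riou, *Algebraic K-theory, $\mathbb A^1$-homotopy and Riemann–Roch theorems*, J. Topol. 3 (2010).
- [Si] A. Sikora, *Topology on the spaces of orderings of groups*, Bull. London Math. Soc. 36 (2004).
- [Sp] M. Spitzweck, *A commutative $\mathbb P^1$-spectrum representing motivic cohomology over Dedekind domains*, Mém. SMF 157 (2018).
- [St] *The Stacks Project*.
- [Su] A. Suslin, *Higher Chow groups and étale cohomology*, Ann. of Math. Stud. 143 (2000).
- [Ta] S. G. Taylor, *Motivic Borel–Moore homology is Borel–Moore motivic homology*, arXiv:2611.19346.
- [Te] J. Tevelev, *Compactifications of subvarieties of tori*, Amer. J. Math. 129 (2007).
- [TT] R. Thomason, T. Trobaugh, *Higher algebraic K-theory of schemes and of derived categories*, Grothendieck Festschrift III (1990).
- [Vo] V. Voevodsky, *On motivic cohomology with $\mathbb Z/l$-coefficients*, Ann. of Math. 174 (2011).
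- [Xu] P. Xu, *A note on cubical Bloch–Levine cycle complexes*, arXiv:2607.01540.
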